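\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Kdim}{\operatorname{Kdim}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}
\title[Frobenius bimodules and chains of prime ideals]{Kernels of Frobenius bimodules and descending chains of prime ideals}
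\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} In this paper we show that every affine noetherian space over a field is the kernel of a Frobenius bimodule between a noetherian domain and a simple principal ideal domain. In particular, every noetherian algebra is a factor ring of a noetherian domain. As applications, we construct over any field a left and right noetherian domain whose prime ideals fail the descending chain condition, and a left and right noetherian ring in which a prime ideal is linked to a strictly larger one. This settles two of the test problems of Goodearl and Warfield.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Intersection theory begins by sorting closed subspaces according to their codimension. On a noetherian scheme this is possible because of Krull's theorem that prime ideals have finite height. The closed subspaces of a noncommutative affine space $\Mod R$ again correspond to the ideals of $R$ \cite{Rosenberg}, and so one would like to know that the primes of a left and right noetherian ring at least satisfy the descending chain condition. The main result of this paper is that they need not. \emph{Over every field there is a left and right noetherian domain whose nonzero proper ideals form a single infinite chain
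\[P_0\supsetneq P_1\supsetneq P_2\supsetneq\cdots,\]
with every $P_n$ completely prime.} In this ring all nonzero primes have infinite height, and there are no primes of height one.

Let us first say what was known. The descending chain condition on primes holds in noetherian PI rings, and in noetherian rings of finite Krull or Gelfand--Kirillov dimension; see \cite{MR}. Jategaonkar showed in 1969 that it can fail if the ring is noetherian on one side only \cite{Jat69}. The two-sided question is one of the test problems in the appendix to \cite{GW}, and as far as we know it has remained open. Another problem on that list, which comes from localization theory, asks whether a clique can contain two distinct comparable primes. This cannot happen under the second layer condition \cite{Jat86}. We show that \emph{a prime ideal of a left and right noetherian ring can be linked to a strictly larger prime.}

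We were led to these examples by the Frobenius bimodules which Pappacena proposed in \cite{Pappacena} as vector bundles on noncommutative spaces. He observed that the modules killed by such a bimodule form a closed subspace, its \emph{kernel}, which in the affine case is cut out by an idempotent ideal \cite[Remark 3.11]{Pappacena}. He also proved that Frobenius bimodules preserve Krull dimension on spaces that are close to commutative \cite[Theorem 4.8]{Pappacena}. Over a commutative domain a nonzero Frobenius bimodule has no kernel. Noncommutative domains behave differently: translation to a wall kills a finite-dimensional representation of $\mathfrak{sl}_2$, and something similar happens for the fixed ring of a quantum torus in characteristic two studied by Hodges and Osterburg \cite{HO}. In these two examples the kernel is a point. We prove that it can be any affine noetherian space at all, even when the bimodule goes to a curve. It can even be a copy of that same curve, and both of our counterexamples come from such a situation.

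Our approach is to start from a free differential algebra and to invert every irreducible matrix that is not compatible with the differential. So many matrices are inverted that the result $S$ is a principal ideal domain, and yet the homology does not change. The ring of cycles $U\subset S$ therefore maps onto an algebra which we may prescribe, and $U$ turns out to be noetherian whenever that algebra is.

Several of the tools are old. Free fields and torsion modules are due to Cohn \cite{Cohn}. The description of a localization in section 2 belongs to the theory developed by Cohn and by Schofield \cite{Schofield}, who also used free constructions to produce unusual principal ideal domains \cite{CS}. Lemma \ref{submodule lemma} is modelled on Bergman's coproduct theorems \cite{Bergman}. The idea behind Lemma \ref{finite homology lemma} appears in Positselski's work on cofibrant differential graded algebras \cite{Positselski}, and Lemma \ref{pullback lemma} is a familiar argument from the theory of idealizers \cite{Robson}. We prove what we need of all this, apart from three standard facts about free algebras.

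The paper is arranged as follows. Section 2 concerns localizations of free algebras. In section 3 we define $S$ and $U$ and establish their properties (Theorem \ref{cycles thm}). In section 4 we realize an arbitrary affine noetherian space as a kernel (Theorem \ref{kernel thm}). Section 5 arranges the construction in a tower, and reads off the comparable linked primes (Theorem \ref{link thm}). In section 6 we assemble the floors of the tower into a noetherian domain with an infinite descending chain of primes (Theorem \ref{dcc thm}). Section 7 discusses what remains of codimension, and the facts quoted from \cite{Cohn} are stated in an appendix.

Throughout, $k$ is an arbitrary field, rings are $k$-algebras, and unadorned tensor products are taken over $k$. Modules are right modules unless we say otherwise. The terms \emph{noetherian} and \emph{principal ideal domain} (PID), when unqualified, refer to both sides.

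\section{Localizations of free algebras}
In this section $A=k\langle Z\rangle$ is the free algebra on a set $Z$, and $D$ is its universal field of fractions. A square matrix over $A$ is \emph{full} if it is invertible over $D$, and a \emph{torsion module} is the cokernel of a full matrix. The torsion modules form an abelian category $\T$ in which every object has finite length. When applied to torsion modules, the words ``simple'', ``length'' and ``composition factor'' always refer to $\T$. A full matrix with simple cokernel is an \emph{atom}. Details may be found in the appendix.

\subsection{Lattices}

\begin{lemma} The image of a homomorphism from a torsion module to $D/A$ is torsion, and $D/A$ is the directed union of its torsion submodules.\label{image lemma}
\end{lemma}

\begin{proof} Let $f:M\rightarrow D/A$ with $M$ torsion. By induction on length, it is enough to show that a nonzero $\ker f$ contains a nonzero torsion module. Pull $D\rightarrow D/A$ back along $f$ to get an exact sequence $0\rightarrow A\rightarrow N\rightarrow M\rightarrow 0$. Then $N\otimes_AD\cong D$, and $\ker f$ is identified with the kernel of $N\rightarrow N\otimes_AD$.

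Write $N=A^r/BA^s$, and let the column $v$ represent a nonzero element of this kernel. The matrices $B$ and $(B\ \ v)$ have the same rank $t$ over $D$, so there is a factorization $(B\ \ v)=P(Q\ \ w)$ over $A$ in which $P$ has $t$ columns. The submodule $K=PA^t/BA^s$ of $N$ is nonzero. It is a quotient of $\coker Q$, and $Q$ has rank $t$, so $K\otimes_AD=0$. Hence $K$ embeds in $\ker f$. Now $K$ is finitely presented, and since $A$ is hereditary $\Tor_1^A(K,D)$ embeds in $\Tor^A_1(M,D)=0$. Thus $K$ is torsion.

If $B$ is full, then each row of $B^{-1}$ defines a homomorphism $\coker B\rightarrow D/A$ whose image contains the entries of that row. So the torsion submodules cover $D/A$. The sum of two of them is an image of their direct sum, and is therefore torsion.
\end{proof}

A \emph{lattice} is a finitely presented submodule $N$ of $D$ such that $N\otimes_AD\rightarrow D$ is bijective and $\Tor_1^A(N,D)=0$. If $N$ is a lattice then so is $dN$ for $0\neq d\in D$, and if $N\subseteq N'$ are lattices then $N'/N$ is torsion. The lattices containing $A$ are the preimages of the torsion submodules of $D/A$, so every finite subset of $D$ lies in one of them. It follows that Lemma \ref{image lemma} holds with $D/N$ in place of $D/A$, for any lattice $N$.

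\subsection{Inverting matrices} Given a set $\Gamma$ of full matrices, we write $A_\Gamma$ for the subring of $D$ generated by $A$ and the entries of the matrices $B^{-1}$, $B\in\Gamma$. Since inverses are unique, $A\rightarrow A_\Gamma$ is an epimorphism of rings. Consequently $J\otimes_AA_\Gamma=J$ for every $A_\Gamma$-module $J$.

Let $\T_\Gamma$ consist of those torsion modules each of whose composition factors occurs in $\coker B$ for some $B\in\Gamma$. A full matrix is injective over $A_\Gamma$, and so
\begin{equation}\Tor_1^A(M,A_\Gamma)=0\qquad\mbox{for all $M\in\T$.}\label{eq:tor}\end{equation}
Thus $-\otimes_AA_\Gamma$ is exact on $\T$, and it follows that it vanishes on $\T_\Gamma$.

\begin{prop} Let $\Gamma$ be a set of full matrices, and put $S=A_\Gamma$.
\begin{enumerate}
\item $S$ is the directed union of the lattices $N\supseteq A$ with $N/A\in\T_\Gamma$.
\item $S$ satisfies the ascending chain condition on principal right ideals and on principal left ideals.
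\end{enumerate}\label{localization prop}
\end{prop}

\begin{proof} (1) These lattices form a directed family by Lemma \ref{image lemma}; let $S'$ be their union. For each of them $(N/A)\otimes_AS=0$, so that $NS=S$. Hence $S'\subseteq S$. Also $S'$ contains the entries of $B^{-1}$ for $B\in\Gamma$, so it remains to see that $S'$ is closed under multiplication. Let $N$ and $N'$ belong to the family and let $s\in N$. Then $(N+sN')/N$ is the image of the map $N'/A\rightarrow D/N$ given by multiplication by $s$, and hence lies in $\T_\Gamma$. Thus $sN'\subseteq S'$.

(2) For $M\in\T$, let $\ell(M)$ be the number of composition factors of $M$ that are not in $\T_\Gamma$. Given lattices $N_1$ and $N_2$, choose a lattice $N$ containing both and set $[N_1:N_2]=\ell(N/N_2)-\ell(N/N_1)$. This index is independent of $N$, additive, and invariant under left multiplication by $D^\times$. Hence $\ell(d)=[A:dA]$ defines a homomorphism $D^\times\rightarrow\Z$.

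If $0\neq s\in S$, choose $N$ as in (1) with $s\in N$. Then $\ell(s)=\ell(N/sA)\geq 0$. If $\ell(s)=0$, then $N/sA\in\T_\Gamma$, so $sS=NS=S$ and $s$ is a unit. Thus $\ell$ strictly decreases along the generators of a strictly ascending chain of nonzero principal right or left ideals.
\end{proof}

\subsection{Adjoining variables} Let $Z'\subseteq Z$, and let $D'\subseteq D$ be the universal field of fractions of $A'=k\langle Z'\rangle$. We write $W$ for the vector space spanned by $Z\setminus Z'$, and grade $A$ by putting $A'$ in degree $0$ and $W$ in degree $1$. Note that $A=A'\oplus(A'\otimes W\otimes A)$ is free as a left $A'$-module.

\begin{lemma} Let $N_0$ be an $A'$-module, let $K$ be a submodule of $N=N_0\otimes_{A'}A$, and put $K_0=K\cap N_0$. Then $K$ is the direct sum of $K_0\otimes_{A'}A$ and a free module.\label{submodule lemma}
\end{lemma}

\begin{proof} After factoring out $K_0\otimes_{A'}A$ we may assume that $K_0=0$, and we must show that $K$ is free. The terms of highest degree of the elements of $K$ span a graded submodule $G$ of the free module $N_{\geq1}=N_0\otimes W\otimes A$. So $G$ is free, and the homogeneous components of $G/GA_{\geq 1}$ are free over $A'$. Lift bases of these components to homogeneous elements of $G$. By induction on degree, the resulting map from a graded free module to $G$ is onto. It splits, so its kernel $G'$ satisfies $G'=G'A_{\geq1}$, and $G'=0$. Thus $G$ has a homogeneous basis. Elements of $K$ having these basis elements as highest terms are independent, and they generate $K$ by induction on degree.
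\end{proof}

Make $D\otimes D$ into a $D$-bimodule by $a(p\otimes q)b=ap\otimes qb$. For $z\in Z$, let $\partial_z:D\rightarrow D\otimes D$ be the derivation which sends $z$ to $1\otimes 1$ and all other variables to $0$. It vanishes on $D'$ if $z\notin Z'$.

\begin{lemma} Keep the above notation.
\begin{enumerate}
\item $\partial_z(A_\Gamma)\subseteq A_\Gamma\otimes A_\Gamma$ for every set $\Gamma$ of full matrices.
\item If $E$ is a subalgebra of $D'$, then multiplication identifies $\bigoplus_{m\geq0}E\otimes(W\otimes E)^{\otimes m}$ with the subring of $D$ generated by $E$ and $W$.
\end{enumerate}\label{derivation lemma}
\end{lemma}

\begin{proof} Part (1) follows from the formula $\partial_z(B^{-1})=-B^{-1}\partial_z(B)B^{-1}$. For (2), take a nonzero element of the direct sum, and a longest word $z_1\cdots z_m$ in $Z\setminus Z'$ whose coefficient $c\in E^{\otimes(m+1)}$ is nonzero. To the image of our element in $D$ apply $\partial_{z_1}$, then apply $\partial_{z_2}$ to the last tensor factor, and so on. The result is $c$, so the image is nonzero.
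\end{proof}

\section{Rings of cycles}
We now put a differential on $A$. The following hypotheses will be assumed until the end of this section.

\begin{notation} The algebra $A=k\langle Z\rangle$ has an automorphism $\sigma$ with $\sigma(z)=\pm z$ for each $z\in Z$, and a $k$-linear map $\delta$ such that
\begin{equation}\delta(ab)=\delta(a)\sigma(b)+a\delta(b),\qquad \sigma\delta=-\delta\sigma,\qquad \delta^2=0.\label{eq:differential}\end{equation}
There is a partition $Z=Z_0\sqcup Z_1$ with the following properties.
\begin{enumerate}
\item[(a)] If $z\in Z_0$, then $\sigma(z)=z$ and $\delta(z)=0$.
\item[(b)] $Z_1$ is well-ordered, and for $z\in Z_1$ the element $\delta(z)$ involves only variables from $Z_0$ and variables from $Z_1$ which precede $z$.
\item[(c)] $Z_1$ contains distinct variables $x_i,y_i$ ($i\in\N$) with $\sigma(x_i)=x_i$ and $\delta(x_i)=y_i$, and neither $x_i$ nor $y_i$ occurs in $\delta(z)$ for $z\neq x_i$.
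\end{enumerate}
Finally, $\Delta$ is a (possibly empty) set of full matrices over $k\langle Z_0\rangle$. We put $E=k\langle Z_0\rangle_\Delta$ and $\Lambda=A_\Delta$, so that $\Lambda$ is generated by $E$ and $Z_1$.\label{notation}
\end{notation}

Both $\sigma$ and $\delta$ extend uniquely to $D$, and \eqref{eq:differential} continues to hold there. Indeed $\sigma\delta\sigma$ and $-\delta$ obey the same product rule and agree on $A$, and once they are known to be equal $\delta^2$ is a derivation vanishing on $A$. On $E$ we have $\sigma=1$ and $\delta=0$.

\begin{defn} A square matrix $B$ over $A$ is \emph{horizontal} if $\delta(B)=BP+Q\sigma(B)$ for some matrices $P,Q$ over $A$. We let $\Gamma(\delta)$ be the set of atoms which are not horizontal, and we set
\[\Gamma=\Delta\cup\Gamma(\delta),\qquad S=A_\Gamma,\qquad U=\{s\in S:\delta(s)=0\},\qquad I=\delta(S).\]
\end{defn}

The set $\Gamma$ is stable under $\sigma$, and $\delta(B^{-1})=-B^{-1}\delta(B)\sigma(B)^{-1}$. So $\Lambda$ and $S$ are stable under $\sigma$ and $\delta$. By \eqref{eq:differential}, $U$ is a $\sigma$-stable subring of $S$, and $I$ is a nonzero $\sigma$-stable ideal of $U$.

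\begin{remark} The construction is left-right symmetric. The pair $(\sigma,\delta\sigma)$ satisfies the hypotheses of Notation \ref{notation} on the opposite ring of $A$. The transpose of $B$ is horizontal for this pair when $\delta\sigma(B)=PB+\sigma(B)Q$ for some $P$ and $Q$, and applying $\sigma$ shows that this happens exactly when $B$ is horizontal. The notion of atom is symmetric as well. Hence the new pair leads to the same sets $S$, $U$ and $I$.\label{symmetry remark}
\end{remark}

Let $M$ be a module over $A$, $\Lambda$ or $S$. A \emph{differential} on $M$ is a $k$-linear map $\nabla$ with $\nabla^2=0$ and $\nabla(ma)=\nabla(m)\sigma(a)+m\delta(a)$. We write $H(M)=\ker\nabla/\im\nabla$, and call $M$ \emph{acyclic} if $H(M)=0$. In particular $H(S)=U/I$ is a ring, and $H(M)$ is an $H(S)$-module if $M$ is a differential $S$-module. A short exact sequence of differential modules gives the usual exact triangle in homology, with a $\sigma$-semilinear connecting map. Differentials pass to extensions of scalars by the rule $\nabla(m\otimes a)=\nabla(m)\otimes\sigma(a)+m\otimes\delta(a)$.

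The rest of the section is devoted to proving the following theorem.

\begin{thm} Assume the hypotheses of Notation \ref{notation}.
\begin{enumerate}
\item $S$ is a simple PID.
\item $I$ is the smallest nonzero ideal of $U$. Moreover $I^2=I$ and $IS=SI=S$.
\item $S$ is finitely generated and projective as a left and as a right $U$-module.
\item The inclusion $\Lambda\subseteq S$ induces an isomorphism $H(\Lambda)\cong U/I$.
\item If $E$ is a PID and $H(\Lambda)$ is noetherian, then $U$ is noetherian.
\end{enumerate}\label{cycles thm}
\end{thm}

\subsection{Principal ideals} The next lemma shows that $\Gamma(\delta)$ is large.

\begin{lemma} For each $d\in D$ there is an $i\in\N$ such that $d+x_i\neq0$ and $(d+x_i)^{-1}\in S$.\label{key lemma}
\end{lemma}

\begin{proof} Only finitely many variables are needed to express $d$. So we can choose $x=x_i$ and $y=y_i$ with $d\in D'$, where $Z'=Z\setminus\{x,y\}$ and the notation is that of section 2.3. By (c), $A'$ is stable under $\sigma$ and $\delta$. Since $\partial_x(d+x)=1\otimes1$, we have $d+x\neq0$.

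\subsubsection*{Step 1} We construct a full matrix $B$. Among the $A'$-lattices in $D'$ which contain $1$ and $d$, choose $N_0$ with $N_0/A'$ of least length. It has a presentation
\[0\rightarrow (A')^{r-1}\xrightarrow{B_0}(A')^r\xrightarrow{\lambda}N_0\rightarrow 0,\]
where $\lambda$ is a row over $D'$ and $B_0$ has rank $r-1$. Pick columns $u,v$ over $A'$ with $\lambda u=1$ and $\lambda v=d$, and put
\[B=(B_0\ \ \ v+ux).\]
Then $\lambda B=(0,\dots,0,d+x)$. It follows that $B$ is full, and that the last row of $B^{-1}$ is $(d+x)^{-1}\lambda$. Hence $(d+x)^{-1}$ is the last entry of $B^{-1}u$, and it suffices to prove that $B\in\Gamma(\delta)$.

\subsubsection*{Step 2} We show that $B$ is an atom. Let $N=N_0\otimes_{A'}A$ and $e=d\otimes1+1\otimes x\in N$, so that $\coker B=N/eA$. As $N_{\geq1}$ is free and $A$ is a domain, we have $\deg(na)=\deg n+\deg a$ whenever $n\in N$ has positive degree and $0\neq a\in A$. In particular $eA\cong A$ and $eA\cap N_0=0$, so $\coker B\neq0$.

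Suppose that $eA\subseteq K\subseteq N$ with $K/eA$ torsion. Then $K\otimes_AD$ has dimension one. By Lemma \ref{submodule lemma}, $K$ is the direct sum of $K_0\otimes_{A'}A$ and a free module, where $K_0=K\cap N_0$.

If $K_0\neq0$, then $K_0\otimes_{A'}D\neq0$ because $K_0\subseteq D$. So the free summand vanishes and $K=K_0\otimes_{A'}A$. This is a graded submodule, and looking at the two components of $e$ we find that $1,d\in K_0$. Now $N/K=(N_0/K_0)\otimes_{A'}A$ is torsion. Applying the retraction $A\rightarrow A'$ shows that $N_0/K_0$ is finitely presented, and $\Tor_j^{A'}(N_0/K_0,D)=\Tor^A_j(N/K,D)=0$ for $j=0,1$. Hence $N_0/K_0$ is a torsion $A'$-module, and so is $K_0/A'$. By minimality $K_0=N_0$, and $K=N$.

If $K_0=0$, then $K=nA$ for some $n$ of positive degree. Write $e=na$. Comparing degrees, we get $a\in A'$ and $n_1a=1\otimes x\otimes1$, where $n_1$ is the component of $n$ in $N_0\otimes W\otimes A'$. Since $1\otimes x\otimes 1$ is part of a basis of this free $A'$-module, $a$ is a unit. Thus $K=eA$.

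\subsubsection*{Step 3} We show that $B$ is not horizontal. Let $\varphi_1,\varphi_2:A\rightarrow D'$ be the homomorphisms which are the identity on $A'$, kill $y$, and send $x$ to $-d$ and $-\sigma(d)$ respectively. Since $A$ is free, there is a linear map $\partial:A\rightarrow D'$ with
\[\partial(ab)=\partial(a)\varphi_2(b)+\varphi_1(a)\partial(b)\]
which sends $y$ to $1$ and every other variable to $0$.

We have $\lambda\varphi_1(B)=0$. The matrix $\varphi_2(\sigma B)=\sigma(\varphi_1B)$ is therefore singular, while its first $r-1$ columns are independent. So $\varphi_2(\sigma B)\mu=0$ for a column $\mu$ with last entry $1$. The variable $y$ does not occur in $B$ or in $\sigma(B)$, and
\[\delta(B)=\bigl(\delta(B_0)\ \ \ \delta(v)+\delta(u)x+uy\bigr).\]
If $\delta(B)=BP+Q\sigma(B)$, then applying $\partial$ gives
\[(0\ \ u)=\varphi_1(B)\partial(P)+\partial(Q)\varphi_2(\sigma B).\]
Multiplying by $\lambda$ on the left and by $\mu$ on the right yields $1=0$, which is absurd.
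\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles thm}(1)--(3)] Let $a,b\in S$ with $a\neq0$, and apply Lemma \ref{key lemma} to $d=a^{-1}b$. The element $c=b+ax_i=a(d+x_i)$ satisfies $a\in cS$, so $aS+bS=cS$. Thus finitely generated right ideals are principal. By Proposition \ref{localization prop}(2) and symmetry, $S$ is a PID.

We claim that $UcS=S$ for every nonzero $c\in S$. Write $UcS=dS$, and choose $y=y_i$ with $\partial_y(d)=0$. Since $y\in U$, we have $d^{-1}yd\in S$. By Lemma \ref{derivation lemma}(1), $d^{-1}\otimes d=\partial_y(d^{-1}yd)$ lies in $S\otimes S$. Hence $d^{-1}\in S$, which proves the claim. In particular $S$ is simple. If $\fb$ is a nonzero ideal of $U$, then the claim gives $\fb S=S$, and so $\fb I=\delta(\fb S)=I$. Together with symmetry, this proves (2).

As $IS=S$, there are finitely many $a_j,b_j\in S$ with $\sum\delta(a_j)\sigma(b_j)=1$. By adding a term with $a_j=1$, we can arrange that also $\sum a_jb_j=0$. Applying $\delta$ then gives $\sum a_j\delta(b_j)=-1$. It now follows from \eqref{eq:differential} that
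\begin{equation}s=\sum\delta(sa_j)\sigma(b_j)=-\sum a_j\delta(b_j\sigma(s))\qquad\mbox{for all $s\in S$.}\label{eq:dual basis}\end{equation}
The maps $s\mapsto\delta(sa_j)$ are left $U$-linear and the maps $s\mapsto\delta(b_j\sigma(s))$ are right $U$-linear. So (3) follows from the Dual Basis Lemma.
\end{proof}

\subsection{Homology} We next show that inverting $\Gamma(\delta)$ has no effect on homology.

\begin{lemma} Let $M$ be a differential $A$-module which is a directed union of submodules belonging to $\T_\Gamma$. Then $M\otimes_A\Lambda$ is acyclic.\label{acyclic lemma}
\end{lemma}

\begin{proof} Let $L\in\T_\Gamma$ be a submodule of $M$. Then $\nabla$ induces a $\sigma$-semilinear map $\bar\nabla:L\rightarrow M/L$. Twisting by $\sigma$ preserves torsion modules, and $M/L$ is a directed union of members of $\T_\Gamma$, so the image of $\bar\nabla$ is in $\T_\Gamma$. Hence $L+\nabla L$ is a differential submodule which belongs to $\T_\Gamma$. Since homology commutes with direct limits, we may assume that $M\in\T_\Gamma$. As $-\otimes_A\Lambda$ is exact on $\T$, induction on length reduces us further to the case $M=L+\nabla L$ with $L$ simple.

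Suppose first that $\bar\nabla\neq0$. Then $\bar\nabla:L\rightarrow M/L$ is bijective. Consequently the differential of $M\otimes_A\Lambda$ maps the subspace $V=L\otimes_A\Lambda$ bijectively to $(M\otimes_A\Lambda)/V$. So $M\otimes_A\Lambda=V\oplus\nabla V$ with $\nabla$ injective on $V$, and $M\otimes_A\Lambda$ is acyclic.

Suppose now that $\bar\nabla=0$, so that $M=L$. Let $B$ be any full $r\times r$ matrix with $L\cong\coker B$, and let the columns of $Q$ represent the images under $\nabla$ of the standard generators. Then $\nabla$ is induced by the map $w\mapsto Q\sigma(w)+\delta(w)$ on $A^r$. Thus the columns of $Q\sigma(B)+\delta(B)$ lie in $BA^r$; that is, $B$ is horizontal. So $L$ is not the cokernel of a member of $\Gamma(\delta)$. Hence $L\in\T_\Delta$, and $L\otimes_A\Lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles thm}(4)] By Proposition \ref{localization prop}(1), the lemma applies to $M=S/A$. We have $\Tor_1^A(M,\Lambda)=0$ by \eqref{eq:tor}, and $S\otimes_A\Lambda=S$. So there is an exact sequence of differential modules $0\rightarrow\Lambda\rightarrow S\rightarrow M\otimes_A\Lambda\rightarrow0$, whose last term is acyclic.
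\end{proof}

\subsection{The ascending chain condition}

\begin{lemma} Assume that $E$ is a PID and that $H(S)$ is right noetherian. If $J$ is a $\delta$-stable right ideal of $S$, then $H(J)$ is a noetherian $H(S)$-module.\label{finite homology lemma}
\end{lemma}

\begin{proof} Call a differential $S$-module \emph{cellular} if it has a finite basis $e_1,\dots,e_r$ with $\nabla e_j\in\sum_{i<j}e_iS$ for all $j$. Such a module is an iterated extension of copies of $S$, so its homology is noetherian. Let $P=J\otimes_ES$, and let $K$ be the kernel of the multiplication map $P\rightarrow J$. We first show that every finite subset of $P$, respectively $K$, lies in a cellular submodule of $P$, respectively $K$.

The $E$-module $J$ is the directed union of its finitely generated $\delta$-stable submodules $J'$. The kernel and image of $\delta$ on $J'$ are finitely generated and torsionfree over a PID, hence free. So $J'$ has a basis which begins with a basis of this kernel, and $J'\otimes_ES$ is cellular. It embeds in $P$ because $S$ is torsionfree, hence flat, over $E$. This deals with $P$.

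For $m\in J$ and $s\in S$, put $[m,s]=ms\otimes1-m\otimes s\in K$. This is zero for $s\in E$, and
\begin{equation}[m,st]=[ms,t]+[m,s]t,\qquad \nabla[m,s]=[\delta m,\sigma s]+[m,\delta s].\label{eq:bracket}\end{equation}
Define $\theta:\bigoplus_{z\in Z_1}J\otimes S\rightarrow K$ by sending $m\otimes s$ in the summand indexed by $z$ to $[m,z]s$. By Lemma \ref{derivation lemma}(1), the rule $m\otimes s\mapsto(-m\,\partial_z(s))_{z\in Z_1}$ defines a map on $P$, and this map is left inverse to $\theta$. On the other hand, the cokernel of $\theta$ in $P$ is a quotient of $J\otimes_AS=J$, so $\theta$ maps onto $K$. Hence the elements $[m,z]$ form an $S$-basis of $K$, as $z$ runs over $Z_1$ and $m$ runs over a $k$-basis of $J$.

Choose a well-ordered $k$-basis of $J$ which begins with a basis of $J\cap U$, and order the $[m,z]$ first by $z$ and then by $m$. By \eqref{eq:bracket} and hypothesis (b), $\nabla[m,z]$ is a combination of earlier basis elements. By transfinite induction, every finite set of basis elements is contained in a finite set which spans a differential submodule, and this submodule is cellular. This deals with $K$.

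We may assume that $J=dS\neq0$. Let $\iota:J\rightarrow P$ be the $S$-linear section with $\iota(d)=d\otimes1$. The map $\nabla\iota-\iota\delta$ is $\sigma$-semilinear, so its image is a cyclic submodule of $K$. Choose a cellular $K'\subseteq K$ containing this image, and a cellular $P'\subseteq P$ containing $K'$ and $\iota(J)$. Then $\iota$ induces a map of differential modules $J\rightarrow P'/K'$ which splits $P'/K'\rightarrow J$. So $H(J)$ is a summand of $H(P'/K')$, which is noetherian because $H(P')$ and $H(K')$ are.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles thm}(5)] Let $\fa_1\subseteq\fa_2\subseteq\cdots$ be right ideals of $U$. As $S$ is noetherian, we may assume that $J=\fa_jS$ is independent of $j$. Then
\[\delta(J)=\fa_jI\subseteq\fa_j\subseteq J\cap U.\]
So $J$ is $\delta$-stable, and the $\fa_j/\delta(J)$ are submodules of $H(J)$. By (4) and Lemma \ref{finite homology lemma}, the chain stops. The left-handed statement follows from Remark \ref{symmetry remark}.
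\end{proof}

\section{Kernels of Frobenius bimodules}
Recall that a bimodule $_UM_S$ is \emph{Frobenius} if it is finitely generated projective on each side and its left and right duals are isomorphic $S,U$-bimodules. Equivalently, $\Hom_S(M,-)$ is adjoint to $-\otimes_UM$ on both sides \cite[Proposition 3.1]{Pappacena}. The \emph{kernel} of $M$ consists of the $U$-modules $N$ with $N\otimes_UM=0$.

\begin{thm} Let $C$ be a nonzero noetherian $k$-algebra. Then there exist a simple PID $S$ and a noetherian subring $U$ of $S$ with the following properties.
\begin{enumerate}
\item $U$ has a smallest nonzero ideal $I$, and $U/I\cong C$.
\item $S$ is finitely generated projective over $U$ on each side.
\item There is a Frobenius $U,S$-bimodule $M$ whose kernel is $\Mod U/I$, and $\Hom_S(M,-)$ is faithful.
\end{enumerate}\label{kernel thm}
\end{thm}

\begin{proof} Take a free differential graded resolution $A'$ of $C$. That is, map a free algebra placed in degree $0$ onto $C$, adjoin variables of degree $1$ whose differentials generate the kernel, and for $n=1,2,\dots$ in turn adjoin variables of degree $n+1$ whose differentials span the cycles of degree $n$. Here $\sigma$ acts by $(-1)^n$ in degree $n$. Then $H(A')\cong C$.

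Let $A$ be obtained from $A'$ by adjoining variables $x_i$ of degree $2$ and $y_i=\delta(x_i)$ of degree $1$, for $i\in\N$. Their span $W$ is an acyclic complex, and $A=\bigoplus_m A'\otimes(W\otimes A')^{\otimes m}$. By the K\"unneth formula, $H(A)\cong C$. Well-order the variables compatibly with degree, and take $Z_0$ and $\Delta$ to be empty. The hypotheses of Notation \ref{notation} then hold, with $E=k$ and $\Lambda=A$. So (1) and (2) follow from Theorem \ref{cycles thm}.

For (3), we use a subscript $\sigma$ to indicate that an action of $U$ has been twisted by $\sigma$. The right dual of $_US_S$ is $S$. We claim that its left dual is $S_\sigma$. The rule $t\mapsto(s\mapsto\delta(st))$ defines a bimodule map $S_\sigma\rightarrow\Hom_U({_US},U)$, which is injective by the second formula in \eqref{eq:dual basis}. By the first formula, any $f\in\Hom_U({_US},U)$ is the image of $\sum a_j\sigma(f(\sigma b_j))$. This proves the claim. Since $\sigma^2=1$, both duals of $M=S\oplus{_\sigma S}$ are isomorphic to $S\oplus S_\sigma$. Thus $M$ is Frobenius, and $\Hom_S(M,-)$ is faithful because $M_S$ is free.

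If $NI=0$, then $N\otimes_UM=0$ because $IM=M$. Conversely, $\delta:S\rightarrow I$ is a surjection of left $U$-modules, so $N\otimes_UM=0$ forces $N\otimes_UI=0$ and $NI=0$.
\end{proof}

Stafford showed that tensoring with a finite-dimensional representation of a Lie algebra need not preserve finite length \cite{Stafford}, so some hypothesis is needed in \cite[Theorem 4.8]{Pappacena}. The following example shows that without one, the dimensions of the two spaces can be arbitrarily far apart.

\begin{example} Take $C=k[t_1,\dots,t_m]$. Since $C$ is a proper factor ring of the noetherian domain $U$, we have $\Kdim U\geq m+1$. Thus $\Hom_S(M,-)$ sends the module $S$, of Krull dimension at most one, to a module of Krull dimension at least $m+1$.\qed
\end{example}

\section{Linked prime ideals}
In this section we arrange for the kernel to be a copy of $\Mod S$, by making each ring in a doubly infinite tower the homology of the next.

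\begin{prop} There is a chain of $k$-algebras
\[\cdots\subseteq S_{n-1}\subseteq U_n\subseteq S_n\subseteq U_{n+1}\subseteq\cdots\qquad(n\in\Z)\]
with the following properties.
\begin{enumerate}
\item The $S_n$ are pairwise isomorphic simple PIDs, and $S_\infty=\bigcup_nS_n$ is a PID.
\item $U_n$ has a smallest nonzero ideal $I_n$. It is idempotent, and $U_n=S_{n-1}\oplus I_n$.
\item $U_n$ is noetherian, and $S_n$ is finitely generated over $U_n$ on each side.
\item Let $0\neq d\in S_{n-1}$ and $s\in S_n$. If $ds\in U_n$ or $sd\in U_n$, then $s\in U_n$.
\end{enumerate}\label{tower prop}
\end{prop}

\begin{proof} Let $A$ be the free algebra on variables $x_{n,i},y_{n,i}$ with $n\in\Z$ and $i\in\N$. We call $n$ the \emph{level} of these variables, and let $A_n$ be generated by the variables of level at most $n$. Define $\sigma_n$ and $\delta_n$ on $A_n$ by $\sigma_n(y_{n,i})=-y_{n,i}$ and $\delta_n(x_{n,i})=y_{n,i}$, all other variables being fixed by $\sigma_n$ and killed by $\delta_n$ respectively. Let $\Gamma(\delta_n)$ be the set of atoms over $A_n$ that are not horizontal for this pair. Inside the universal field of fractions of $A$, put
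\[S_n=(A_n)_{\Gamma_n},\qquad\mbox{where }\Gamma_n=\bigcup_{m\leq n}\Gamma(\delta_m).\]
For each $n$ we are in the situation of Notation \ref{notation}, where $Z_1$ is the set of variables of level $n$, ordered as $y_{n,0},x_{n,0},y_{n,1},x_{n,1},\dots$, and $\Delta=\Gamma_{n-1}$. Thus $E=S_{n-1}$ and $S=S_n$. Let $U_n$ and $I_n$ be the kernel and image of $\delta_n$ on $S_n$.

(1) Theorem \ref{cycles thm}(1) makes no assumption on $E$, so every $S_n$ is a simple PID. The automorphism which raises levels by one carries $S_n$ onto $S_{n+1}$. Finitely generated one-sided ideals of the union $S_\infty$ are principal. Since $S_\infty=A_\Gamma$ for $\Gamma=\bigcup_n\Gamma_n$, Proposition \ref{localization prop}(2) shows that $S_\infty$ is a PID.

(2) Let $W$ be the span of the variables of level $n$, an acyclic complex. By Lemma \ref{derivation lemma}(2) we have $\Lambda=\bigoplus_mE\otimes(W\otimes E)^{\otimes m}$, and so $H(\Lambda)=E=S_{n-1}$. Now apply parts (2) and (4) of Theorem \ref{cycles thm}.

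(3) As $E=H(\Lambda)=S_{n-1}$ is a PID, this follows from parts (3) and (5) of Theorem \ref{cycles thm}.

(4) We have $\delta_n(ds)=d\delta_n(s)$ and $\delta_n(sd)=\delta_n(s)d$, and $S_n$ is a domain.
\end{proof}

Let $P$ and $Q$ be primes of a noetherian ring $T$. There is a \emph{link} $P\leadsto Q$ if, for some ideal $\fa$ with $PQ\subseteq\fa\subsetneq P\cap Q$, the bimodule $(P\cap Q)/\fa$ is torsionfree as a left $T/P$-module and as a right $T/Q$-module. The connected components of the graph of links are the \emph{cliques} of $T$; see \cite{GW, Jat86}.

\begin{thm} There is a noetherian $k$-algebra $T$ with completely prime ideals $P\subsetneq Q$ such that $P\leadsto Q$. In particular, a clique can contain distinct comparable primes.\label{link thm}
\end{thm}

\begin{proof} Since $U_1/I_1\cong S_0\cong S_1$, there is a surjective homomorphism $\pi:U_1\rightarrow S_1$ with kernel $I_1$. Let $N$ be the $U_1$-bimodule $S_1$, where $U_1$ acts through the inclusion on the left and through $\pi$ on the right. It is finitely generated on each side. So the ring $T=U_1\oplus N$, with $N^2=0$, is noetherian.

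Put $P=N$ and $Q=I_1\oplus N$. Then $P\subsetneq Q$, and $T/P\cong U_1$ and $T/Q\cong S_1$ are domains. We have $P\cap Q=N$ and $PQ=NI_1=0$. Finally, $N$ is torsionfree over $T/P$ on the left and over $T/Q$ on the right, because $S_1$ is a domain.
\end{proof}

\section{Descending chains of prime ideals}
From now on we use nothing about the tower except the statement of Proposition \ref{tower prop}. For $n\geq0$, define subspaces of $S_\infty$ by
\[R_n=S_0\oplus I_1\oplus\cdots\oplus I_n,\qquad R=\bigcup_{n\geq0}R_n,\qquad P_n=\bigoplus_{j>n}I_j.\]
These sums are direct, as is $S_n\oplus P_n$, because $S_{j-1}\cap I_j=0$. Each $I_j$ is closed under multiplication and is an $S_{j-1}$-bimodule. It follows that $R_n$ and $R$ are subrings, that $P_n$ is an ideal of $R$ with $R=R_n\oplus P_n$, and that $P_n$ is an $S_n$-bimodule. Note also that $R\cap S_n=R_n$. We need two lemmas in order to show that $R$ is noetherian.

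\begin{lemma} $S_n$ is a noetherian $R_n$-module for all $n\geq0$. In particular $R_n$ is right noetherian.\label{pullback lemma}
\end{lemma}

\begin{proof} This is clear for $n=0$. Let $n\geq 1$, and let $N_1\subseteq N_2\subseteq\cdots$ be $R_n$-submodules of $S_n$. As $S_n$ is a noetherian $U_n$-module, we may assume that $N=N_jU_n$ is independent of $j$. Then $NI_n=N_jI_n\subseteq N_j\subseteq N$. The module $N/NI_n$ is finitely generated over $U_n/I_n\cong S_{n-1}$, so by induction it is noetherian over $R_n/I_n\cong R_{n-1}$. Hence the chain stops.
\end{proof}

\begin{lemma} Let $0\neq d\in S_n$ and $s\in S_\infty$. If $ds\in S_n\oplus P_n$, then $s\in S_n\oplus P_n$.\label{division lemma}
\end{lemma}

\begin{proof} We have $s\in S_m$ for some $m\geq n$, and we use induction on $m$. There is nothing to prove if $m=n$. If $m>n$, then $ds$ lies in
\[S_m\cap(S_n\oplus P_n)=S_n\oplus I_{n+1}\oplus\cdots\oplus I_m\subseteq U_m.\]
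So $s\in U_m$ by Proposition \ref{tower prop}(4). Write $s=s'+t$ with $s'\in S_{m-1}$ and $t\in I_m$. Then $ds'=ds-dt\in S_n\oplus P_n$, and the induction hypothesis applies to $s'$.
\end{proof}

\begin{thm} The $k$-algebra $R$ is a left and right noetherian domain. Its nonzero proper ideals are precisely
\[P_0\supsetneq P_1\supsetneq P_2\supsetneq\cdots,\]
and each of them is completely prime and idempotent. In particular, the prime ideals of a noetherian ring need not satisfy the descending chain condition.\label{dcc thm}
\end{thm}

\begin{proof} Let $\fa$ be a nonzero right ideal of $R$, and put $\fa_n=\fa\cap R_n$. Since $S_\infty$ is noetherian, we can choose $n$ with $\fa S_\infty=\fa_nS_\infty$. Write $\fa_nS_n=dS_n$. As $P_n$ is a left $S_n$-module,
\[dP_n=\fa_nP_n\subseteq\fa_nR.\]
Any $a\in\fa$ lies in $dS_\infty$, so by Lemma \ref{division lemma} we have $a=ds+dt$ with $s\in S_n$ and $t\in P_n$. Here $dt\in\fa_nR$, and therefore $ds\in\fa\cap S_n=\fa_n$. Thus $\fa=\fa_nR$, which is finitely generated by Lemma \ref{pullback lemma}. The statement of Proposition \ref{tower prop} is left-right symmetric, so $R$ is left noetherian as well.

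Each $I_j$ is nonzero and idempotent, so the $P_n$ are distinct and idempotent. They are completely prime because $R/P_n\cong R_n$ is a domain.

Finally, let $\fa$ be a nonzero proper ideal of $R$. Pick $0\neq c\in\fa$, say $c\in R_m$. Since $S_m$ is simple,
\[\fa\supseteq P_mcP_m=P_mS_mcS_mP_m=P_m^2=P_m.\]
Let $n\geq0$ be least with $P_n\subseteq\fa$, so that $\fa=\fa_n\oplus P_n$. Suppose that $\fa_n\neq0$. Then $n\geq1$, because $R_0=S_0$ is simple. Now $I_n\fa_nI_n$ is a nonzero ideal of $U_n$, and hence contains $I_n$. This gives $P_{n-1}\subseteq\fa$, a contradiction. So $\fa=P_n$.
\end{proof}

\begin{cor} Every nonzero prime ideal of $R$ has infinite height, and $R$ has no prime ideal of height one. The noetherian space $\Mod R$ has no maximal proper closed subspace.\label{height cor}
\end{cor}

\begin{proof} The nonempty proper closed subspaces of $\Mod R$ are the $\Mod R/P_n$, and all three statements can be read off from the theorem.
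\end{proof}

\section{Codimension on noncommutative spaces?}
We close by returning to the question with which we began. Corollary \ref{height cor} shows that one cannot assign finite codimensions to the integral closed subspaces of a general noetherian space so that proper inclusions are respected, even when the space is affine and integral. Theorems \ref{kernel thm} and \ref{link thm} show that noetherian bimodules do not control dimension either: such a bimodule can be faithful on one side and supported on a proper closed subspace on the other. An intersection theory built on Frobenius bimodules therefore needs some hypothesis beyond the ascending chain condition, such as the dimension preserving property of \cite[Section 4]{Pappacena}.

Our examples are large. They contain free subalgebras, and $R$ is not finitely generated as a $k$-algebra. We do not know whether the descending chain condition on primes can fail in a finitely generated noetherian algebra, or in a fully bounded noetherian ring. Nor does the method produce uncountable chains of ideals, because Lemma \ref{pullback lemma} does not survive the passage to the limit.

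\appendix
\section{Basic results and definitions for free algebras}
Here are the facts from \cite{Cohn} that are used in the paper. Let $A=k\langle Z\rangle$, where $Z$ is any set.

\begin{thm}[{\cite[Chapter 2]{Cohn}}] Every submodule of a free left or right $A$-module is free, and free modules have unique rank.
\end{thm}

In particular $A$ is hereditary, and a finitely generated submodule of a finitely presented module is finitely presented. The \emph{inner rank} of a matrix $B$ over $A$ is the least $t$ for which there is a factorization $B=PQ$ where $P$ has $t$ columns. An $r\times r$ matrix is \emph{full} if its inner rank is $r$.

\begin{thm}[{\cite[Sections 7.1, 7.2 and 7.5]{Cohn}}] $A$ embeds in a division ring $D$, its universal field of fractions, with the following properties.
\begin{enumerate}
\item The rank over $D$ of any matrix over $A$ is equal to its inner rank.
\item Every element of $D$ is an entry of the inverse of a full matrix.
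\item A ring homomorphism from $A$ which makes all full matrices invertible extends uniquely to $D$.
\end{enumerate}
\end{thm}

By (3), automorphisms of $A$ extend uniquely to $D$. So do derivations from $A$ to a $D$-bimodule $N$, as one sees by mapping $A$ to the ring $D\oplus N$ with $N^2=0$. If $Z'\subseteq Z$, then $k\langle Z'\rangle$ is a retract of $A$. Its full matrices therefore remain full over $A$, and its universal field of fractions is the division subring of $D$ that it generates.

An $A$-module is \emph{torsion} if it is the cokernel of a full matrix. Equivalently, it is a finitely presented module $M$ with $M\otimes_AD=\Tor_1^A(M,D)=0$.

\begin{thm}[{\cite[Section 3.2]{Cohn}}] The torsion modules are closed under extensions, and the kernel, image and cokernel of a homomorphism between torsion modules are torsion. In the resulting abelian category $\T$ every object has finite length.
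\end{thm}

If $B$ is a full $r\times r$ matrix, then the torsion submodules of $\coker B$ are the modules $PA^r/BA^r$, where $B=PQ$ is a factorization into square matrices. Thus $B$ is an atom if and only if it is neither invertible nor a product of two noninvertible square matrices. This condition is left-right symmetric.

\end{document}
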